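\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\spine}{spine}

\begin{document}

\title{Regularity of capillary minimizers for almost every contact angle}
\author{Claude}
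\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a compact Riemannian manifold with boundary of dimension at most seven, for almost every contact angle, all minimizers of the capillary energy are smooth up to the boundary. The metric, the potential and the Dirichlet data are not perturbed. For general angles, smoothness was known up to dimension five. In every dimension we show that, for almost every angle, the boundary singular set has codimension greater than six in the interface. We apply our theorem to obtain generic smoothness of droplets of prescribed volume up to dimension seven.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the singularities that a minimizing capillary hypersurface may have along the wall of its container. Let $(X^{n+1},g)$ be a smooth, compact, connected Riemannian manifold with boundary, and let $\beta:\partial X\to(0,\pi)$ and $h:X\to\R$ be smooth. The Gauss free energy of a set $E\subset X$ of finite perimeter is
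\begin{equation}\label{eqn:energy}
\cA_{\beta,h}(E)=\cH^n(\partial^*E\cap\mathring X)-\int_{\partial^*E\cap\partial X}\cos\beta\,d\cH^n+\int_E h\,d\cH^{n+1}.
\end{equation}
The interface of $E$ is $M=\overline{\partial^*E\cap\mathring X}$. If $E$ is a minimizer, then away from a closed set $\sing M$ the interface is a smooth hypersurface of prescribed mean curvature, which meets $\partial X$ at the angle $\beta$, measured inside $E$.

In the interior, $\sing M$ has dimension at most $n-7$. At the boundary, $\eps$-regularity is due to Taylor \cite{Tay} and De Philippis--Maggi \cite{DPM} for minimizers, and to De Masi--Edelen--Gasparetto--Li \cite{DEGL} and Wang \cite{Wang} for varifolds. These theorems reduce the size of the boundary singular set to a question about cones. Let $k_*(\theta)$ be the least $n$ for which there is a non-flat minimizing cone with contact angle $\theta$ in $\R^{n+1}_+$. For a constant angle $\theta$, the boundary singular set then has dimension at most $n-k_*(\theta)$.

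One expects $k_*(\theta)=7$ for all $\theta$, see \cite{ELZ}. This would make minimizers smooth in ambient dimension at most seven, as area-minimizing hypersurfaces are. Chodosh--Edelen--Li \cite{CEL} proved $k_*\geq4$, and $k_*\ge7$ near $\pi/2$. Their reduction of small angles to the one-phase Bernoulli problem, combined with the recent classification in \cite{OAI}, gives $k_*\geq7$ near $0$ and $\pi$. Singular minimizing cones in $\R^8_+$ are constructed in \cite{FTW}. For general angles the best bound is $k_*\geq5$, due to Wang--Zhang \cite{WZ}, who build on Pacati--Tortone--Velichkov \cite{PTV}. Ambient dimensions six and seven have thus remained out of reach for most angles.

We prove that in any given container the expected smoothness does hold, for almost every angle. We do not classify cones, and whether $k_*(\theta)=7$ for all $\theta$ remains open. We show instead that any further singularities are destroyed by changing the angle.

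\subsection{Regularity at almost every angle}

Fix a relatively open set $U\subset X$ (possibly $U=X$) and a set $E_*\subset X$ of finite perimeter. Let $I\subset\R$ and $J\subset(0,\pi)$ be compact intervals such that $\beta+t$ takes values in $J$ for all $t\in I$. Denote by $\cM_t$ the set of solutions of
\begin{equation}\label{eqn:problem}
\min\{\cA_{\beta+t,h}(E):E\setminus U=E_*\setminus U\}.
\end{equation}
For constant $\beta$, varying $t$ simply varies the contact angle.

\begin{theorem}[Smoothness for almost every angle]\label{thm:main}
Suppose $n+1\leq7$. Then for almost every $t\in I$, the interface of every $E\in\cM_t$ is smooth in $U$, up to and including $\partial X$. The exceptional set of $t$ has Hausdorff dimension less than $1$, and is closed if $U=X$.
\end{theorem}

This follows from an estimate which holds in all dimensions.

\begin{theorem}[Size of the boundary singular set]\label{thm:dim}
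There is $\gamma=\gamma(n,J)\in(0,1/2)$ with the following property. Let $k$ be an integer with $k\le k_*(\theta)$ for all $\theta\in J$; one can always take $k=5$.
\begin{enumerate}
\item If $n\leq k+1$, then $\sing M\cap\partial X\cap U=\emptyset$ for every $E\in\cM_t$, for all $t\in I$ outside a set of Hausdorff dimension at most $(n-k)_+/(1+\gamma)$.
\item If $n\geq k+2$, then for almost every $t\in I$ and every $E\in\cM_t$,
\[
\dim_{\cH}(\sing M\cap\partial X\cap U)\leq n-k-1-\gamma .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $J$ lies close to $0$, $\pi/2$ or $\pi$, we may take $k=7$. For almost every such angle there are then no boundary singularities up to ambient dimension nine.
\end{remark}

\begin{remark}
As pointed out in \cite{CEL}, boundary regularity is a main obstacle to using capillary minimizers in comparison geometry. Replacing $\beta$ by $\beta+t$ does not change $\nabla\beta$, and for small $t$ it preserves strict inequalities between the data. In any argument which allows this replacement, Theorem \ref{thm:main} supplies smooth minimizers up to dimension seven.
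\end{remark}

\subsection{Droplets of prescribed volume}

Minimizers of \eqref{eqn:energy} under a constraint $|E|=m$ need not be ordered as the angle varies, and order is essential to our proofs. We can nevertheless treat them if the potential and the volume may also be perturbed.

\begin{theorem}[Generic droplets are smooth]\label{thm:drop}
Suppose $n+1\leq7$ and $0<\alpha<1$. Consider the triples $(\beta,h,m)$ with $\beta,h$ smooth as above and $0<m<|X|$, using the $C^\infty$ topology for $\beta$ and the $C^{0,\alpha}$ topology for $h$. For an open and dense set of triples, every minimizer of $\cA_{\beta,h}$ among sets of volume $m$ has an interface which is smooth up to $\partial X$.
\end{theorem}

\subsection{Idea of proof and plan of the paper}

Generic regularity of area-minimizing hypersurfaces goes back to Hardt--Simon \cite{HS} and Smale \cite{Smale}. We follow the scheme of Figalli--Ros-Oton--Serra \cite{FRS}, which Chodosh--Mantoulidis--Schulze \cite{CMS1,CMS2} carried out for area minimizers and Fern\'andez-Real--Yu \cite{FY} for the one-phase problem. One bounds the dimension of the union of the singular sets of an ordered family, and shows that the parameter is H\"older continuous on this union with exponent larger than one. The work \cite{FY}, where the Dirichlet data vary, is the closest analogue of ours. Here the Dirichlet data are fixed and the functional varies. Section \ref{sec:prelim} collects the known results that we use.

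\vspace{2mm}
\textbf{Decay estimate.} Near a singular cone, the gap between two ordered minimizers is modeled on a positive Jacobi field, and the difference of their angles enters as a source in its boundary condition. The source has a favorable sign, so the gap bounds the difference of angles from above. In Section \ref{sec:decay} we show that the gap also decays at a definite rate as one moves to larger scales. No analogue of Simons' eigenvalue bound is available for general angles, but the function $1-\cos\theta\,\nu\cdot e_1$ and compactness give a positive rate, and this suffices. We measure the gap by its median, so that no estimate near the singular set is needed.

\vspace{2mm}
\textbf{Maximum principle.} In Section \ref{sec:max} we deduce that two nested minimizing cones coincide, whatever their singular sets. It follows that singular points of nearby minimizers accumulate only along the spine of a cone.

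\vspace{2mm}
\textbf{Regularity results.} Section \ref{sec:families} combines these two facts for an ordered family of minimizers. The theorems above are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $\R^{n+1}_+=\{x_1>0\}$ and $\R^n=\{x_1=0\}$. Sets of finite perimeter are identified up to null sets, and $|E|$ is the volume of $E$. The interfaces of $E,E',E_i,E_t$ are denoted by $M,M',M_i,M_t$, and likewise for cones $C,C'$. The wetted region of $E$ is $W=\partial^*E\cap\partial X$. We write $\nu$ for the outward unit normal of $E$ and $N$ for the inward unit normal of $\partial X$. A point of $M$ belongs to $\reg M$ if $M$ is nearby a smooth hypersurface with boundary $M\cap\partial X$, along which $g(\nu,N)=\cos\beta$.

\subsection{Minimizers and cones}

A set \emph{minimizes} in a relatively open set if its energy is not decreased by changes compactly supported there. We write $\cA_\theta$ for \eqref{eqn:energy} in the Euclidean half-space with $\beta\equiv\theta$ and $h\equiv0$. An \emph{entire minimizer} minimizes $\cA_\theta$ in every ball. A \emph{minimizing cone} is a dilation-invariant entire minimizer with non-empty interface. It is \emph{flat} if it equals $\{x\cdot a<0\}\cap\R^{n+1}_+$ for a unit vector $a$ with $a_1=\cos\theta$. Let $\cC_\theta$ be the set of non-flat minimizing cones.

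For $x\in\partial X$ let $E_{x,\rho}$ be the set $E$ written in Fermi coordinates centered at $x$ and dilated by $1/\rho$. It is well defined up to a rotation of $\R^n$. If $x_i\to x$ and $\rho_i\to0$, the correspondingly rescaled data $(g,\beta,h)$ converge smoothly on compact sets to $(g_{eucl},\beta(x),0)$.

We use the following known results.

\begin{enumerate}
\item[(P1)] \emph{Compactness} \cite{DPM}. Suppose the data $(g_i,\beta_i,h_i)$ converge smoothly, with limit angle in $(0,\pi)$, and $E_i$ minimize in a fixed open set. Then a subsequence converges in $L^1_{loc}$ to a minimizer $E$ for the limit data. The wetted regions converge in $L^1_{loc}$, and $M_i\to M$ both as Radon measures and locally in the Hausdorff distance. Interfaces satisfy uniform upper and lower area density bounds.
\item[(P2)] \emph{Regularity} \cite{DPM}. In (P1), the convergence is smooth and with multiplicity one near each point of $\reg M$. In particular, limits of singular points are singular. The set $\sing M\cap\mathring X$ is empty for $n\le6$, and has dimension at most $n-7$ otherwise.
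\item[(P3)] \emph{Tangent cones.} By the monotonicity formula \cite{KT}, \cite[Section 2.4]{DEGL}, every limit of $E_{x,\rho}$ as $\rho\to0$, with $x\in M\cap\partial X$, is a minimizing cone. It is flat if and only if $x\in\reg M$.
\item[(P4)] \emph{Low dimensions} \cite{WZ}. We have $k_*(\theta)\geq5$ for every $\theta$. The singular set of a minimizer has dimension at most $n-5$.
\item[(P5)] \emph{Connectedness} \cite{ELZ}. For an entire minimizer with $M\neq\emptyset$, the manifold $\reg M$ is connected and has non-empty boundary. A minimizing cone for which $\reg M$ is totally geodesic is flat.
\end{enumerate}

By (P1) and (P2), the set of pairs $(\theta,C)$ with $\theta\in J$ and $C\in\cC_\theta$ is compact. For $C\in\cC_\theta$, the set $\spine C=\{z\in\R^n:C+z=C\}$ is a linear subspace. The cross-section of $C$ orthogonal to it is again a non-flat minimizing cone, so
\begin{equation}\label{eqn:spine}
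\dim\spine C\leq n-k_*(\theta).
\end{equation}
We also recall that
\begin{equation}\label{eqn:submod}
\cA_{\beta,h}(E\cap E')+\cA_{\beta,h}(E\cup E')\leq\cA_{\beta,h}(E)+\cA_{\beta,h}(E').
\end{equation}

\subsection{The linearized problem}\label{sec:linear}

Let $M$ be the interface of a minimizing cone with angle $\theta$. On $\reg M$ let $A(\xi,\zeta)=D_\xi\nu\cdot\zeta$, let $\eta$ be the outward conormal, and set
\[
\cL=\Delta+|A|^2,\qquad \cB=\partial_\eta-q,\qquad q=\cot\theta\,A(\eta,\eta).
\]
Along the boundary $e_1=\cos\theta\,\nu-\sin\theta\,\eta$, and $\eta$ is a principal direction.

Consider a variation of $\reg M$ which keeps the boundary in $\R^n$ and has normal speed $v$. Its conormal speed at the boundary is $v\cot\theta$. The mean curvature varies by $-\cL v$, and the boundary value of $\nu\cdot e_1$ varies by
\begin{equation}\label{eqn:lin-angle}
(-\nabla v+v\cot\theta\,D_\eta\nu)\cdot e_1=\sin\theta\;\cB v .
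\end{equation}
In particular $v=z\cdot\nu$ solves $\cL v=0$, $\cB v=0$ for every $z\in\R^n$.

The function $F=1-\cos\theta\,\nu\cdot e_1$, which also appears in \cite{ELZ,WZ}, satisfies $1-|\cos\theta|\le F\le2$ and
\begin{equation}\label{eqn:F}
\cL F=|A|^2,\qquad \cB F=0 .
\end{equation}
Indeed $\cL(\nu\cdot e_1)=0$, and on the boundary $F=\sin^2\theta$ and $\partial_\eta F=\cos\theta\sin\theta\,A(\eta,\eta)$.

The next lemma is the reason why a change of angle forces the interface to move.

\begin{lemma}[Harnack inequality with a boundary source]\label{lem:harnack}
For every non-empty compact $K\subset\reg M$ there is a constant $\Lambda$ such that
\begin{equation}\label{eqn:harnack}
a+\sup_Kv\leq\Lambda\inf_Kv
\end{equation}
whenever $v\geq0$ solves $\cL v=0$, $\cB v=a$ on $\reg M$ for a constant $a\geq0$. The same holds for non-negative solutions of $\cL'v=0$, $\cB'v=af$ on a sufficiently large compact part of $\reg M$, provided $(\cL',\cB',f)$ is sufficiently close there to $(\cL,\cB,1)$ in the smooth topology.
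\end{lemma}

\begin{proof}
By (P5), $\reg M$ is connected. Chaining the interior Harnack inequality and its version for oblique boundary conditions \cite{Lie}, we get
\begin{equation}\label{eqn:harnack0}
\sup_{K'}v\leq\Lambda(K')\Big(\inf_{K'}v+a\Big)
\end{equation}
for each compact $K'\subset\reg M$. It remains to bound $a$ by a multiple of $\inf_Kv$.

If this were impossible, there would be solutions $v_i\ge0$ with $a_i=1$ and $\inf_Kv_i\to0$, on domains exhausting $\reg M$, with data converging to $(\cL,\cB,1)$. By \eqref{eqn:harnack0} and Schauder estimates, a subsequence converges to some $v\geq0$ with $\cL v=0$ and $\cB v=1$, which vanishes at a point of $K$. At a boundary zero we would have $\cB v=\partial_\eta v\leq0$. An interior zero forces $v\equiv0$ by the strong maximum principle. Since the boundary is non-empty, both cases contradict $\cB v=1$.
\end{proof}

\section{Decay estimate}\label{sec:decay}

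The main result of this section compares the gap between two ordered minimizers at two scales. We may assume $n\geq5$, since otherwise $\cC_\theta$ is empty.

\begin{definition}
Given two interfaces $M,M'$ and a center $x$, the \emph{median gap} at scale $\rho$ is
\[
d(\rho)=\inf\Big\{a\geq0:\ \cH^n\big(\{y\in M\cap B_\rho(x):\dist(y,M')\leq a\}\big)\geq\tfrac12\cH^n(M\cap B_\rho(x))\Big\}.
\]
\end{definition}

The median gap scales like a length. If $a\leq\dist(\cdot,M')\leq b$ on more than half of $M\cap B_\rho(x)$, then $a\leq d(\rho)\leq b$.

\begin{theorem}[Decay of the gap]\label{thm:decay}
There is $\gamma=\gamma(n,J)\in(0,1/2)$ with the following property. Let $\theta\in J$, let $(g_i,\beta_i,h_i)\to(g_{eucl},\theta,0)$ smoothly on compact subsets of $\overline{\R^{n+1}_+}$, and let $\tau_i\to0$ and $R_i\to\infty$ be numbers. Let $E_i$ and $E_i'$ minimize $\cA_{\beta_i,h_i}$ and $\cA_{\beta_i+\tau_i,h_i}$, respectively, in $(B_{R_i},g_i)$. Assume that
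\begin{enumerate}
\item for each $i$, either $\tau_i\geq0$ and $E_i'\subset E_i$, or $\tau_i\leq0$ and $E_i\subset E_i'$;
\item $E_i$ and $E_i'$ converge to the same cone $C\in\cC_\theta$.
\end{enumerate}
Let $d_i$ be the median gap of $M_i,M_i'$ with center $0$. Then there is $L\geq2$ such that, along a subsequence,
\begin{equation}\label{eqn:decay}
d_i(L)\leq L^{-\gamma}d_i(1)\qquad\text{and}\qquad|\tau_i|\leq L\,d_i(1).
\end{equation}
\end{theorem}

We first treat the linear problem. For $C\in\cC_\theta$ let $\Sigma=\reg M\cap\partial B_1$, and define
\[
Q(\phi)=\int_\Sigma\big(|\nabla\phi|^2-|A|^2\phi^2\big)-\int_{\partial\Sigma}q\,\phi^2,\qquad\phi\in C_c^\infty(\Sigma).
\]
Here $\partial\Sigma\subset\Sigma$, so $\phi$ need not vanish on $\partial\Sigma$.

\begin{lemma}[Uniform negative direction]\label{lem:gap}
There is $\mu=\mu(n,J)>0$ such that for all $\theta\in J$ and $C\in\cC_\theta$, some $\phi\in C_c^\infty(\Sigma)$ satisfies $\int_\Sigma\phi^2=1$ and $Q(\phi)\leq-\mu$.
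\end{lemma}

\begin{proof}
Fix $C$. Since $F$ is $0$-homogeneous, \eqref{eqn:F} also holds on $\Sigma$. Integrating by parts,
\[
Q(F\chi)=\int_\Sigma F^2|\nabla\chi|^2-\int_\Sigma F|A|^2\chi^2\qquad\text{for all }\chi\in C_c^\infty(\Sigma).
\]
By (P4), the compact set $\overline\Sigma\setminus\Sigma$ is $\cH^{n-3}$-null. Together with the area bounds, the usual covering argument gives cutoffs $\chi_j\in C_c^\infty(\Sigma)$ with $\chi_j\to1$ locally uniformly and $\int|\nabla\chi_j|^2\to0$. By (P5), $A\not\equiv0$. Hence $Q(F\chi_j)<0$ for large $j$.

By (P2), this test function can be transplanted to the link of every cone sufficiently close to $C$ with angle sufficiently close to $\theta$, and its Rayleigh quotient changes arbitrarily little. The lemma follows from the compactness of the set of pairs $(\theta,C)$.
\end{proof}

We now fix $\gamma\in(0,1/2)$ such that $2\gamma(n-2-2\gamma)\leq\mu$. The next lemma is a capillary form of Simon's decay estimate for positive Jacobi fields, compare \cite{Sim08,CMS2}.

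\begin{lemma}[Positive Jacobi fields decay]\label{lem:jacobi}
Let $\theta\in J$, $C\in\cC_\theta$, and let $K\subset\reg M$ be compact. There is a constant $\Lambda_1$ such that every $\omega\geq0$ solving $\cL\omega=0$, $\cB\omega=a$ on $\reg M$, for a constant $a\geq0$, satisfies
\[
\sup_{LK}\omega\leq\Lambda_1L^{-2\gamma}\inf_K\omega\qquad\text{for all }L\geq1.
\]
\end{lemma}

\begin{proof}
Take $\phi$ from Lemma \ref{lem:gap}. Enlarging $K$, we may assume $\spt\phi\subset K$. By Lemma \ref{lem:harnack} we may assume $\omega>0$. On $\R\times\Sigma$ the function $w(s,p)=\log\omega(e^sp)$ satisfies
\[
w_{ss}+w_s^2+(n-2)w_s=-\Delta_\Sigma w-|\nabla_\Sigma w|^2-|A|^2,\qquad\partial_\eta w\geq q\ \text{ on }\partial\Sigma.
\]
Set $y(s)=\int_\Sigma\phi^2w(s,\cdot)$. We multiply the equation by $\phi^2$ and integrate by parts. Since $(y')^2\leq\int\phi^2w_s^2$,
\begin{align*}
y''+(y')^2+(n-2)y'&\leq\int_\Sigma\big(2\phi\nabla\phi\cdot\nabla w-\phi^2|\nabla w|^2-|A|^2\phi^2\big)-\int_{\partial\Sigma}q\phi^2\\
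&\leq Q(\phi)\leq-2\gamma(n-2-2\gamma).
\end{align*}
Thus $z=y'+2\gamma$ satisfies $z'\leq-z(z+n-2-4\gamma)$ on all of $\R$, where $n-2-4\gamma>0$.

Suppose $z(s_0)>0$. Then $z\geq z(s_0)$ and $(1/z)'\geq1$ on $(-\infty,s_0]$, which is impossible since $1/z$ is positive there. Hence $y'\leq-2\gamma$, and
\[
\inf_{LK}\omega\leq e^{y(\log L)}\leq L^{-2\gamma}e^{y(0)}\leq L^{-2\gamma}\sup_K\omega .
\]
The function $\omega(L\,\cdot)$ solves the same problem with $La$ in place of $a$. Applying Lemma \ref{lem:harnack} to it and to $\omega$ gives the claim, with $\Lambda_1=\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
\emph{Step 1: The equation for the gap.} Let $M$ be the interface of $C$. Choose a smooth vector field $Y$ near $\reg M$, tangent to $\R^n$ along $\R^n$, with $Y\cdot\nu=1$ on $\reg M$. Its flow gives tubular coordinates around each compact part of $\reg M$. By (P2), in these coordinates $M_i$ and $M_i'$ are the graphs of functions $u_i$ and $u_i'$. These are defined on domains exhausting $\reg M$, and tend to zero smoothly on compact sets. By hypothesis (1), either $\tau_i\geq0$ and $u_i\geq u_i'$, or $\tau_i\leq0$ and $u_i\leq u_i'$. Put $v_i=|u_i-u_i'|$.

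For a small function $u$, let $\mathsf H_i(u)$ be the $g_i$-mean curvature of its graph plus $h_i$. Let $\mathsf Y_i(u)$ be the value of $g_i(\nu,N)-\cos\beta_i$ along the boundary of the graph. Then $\mathsf H_i(u_i)=\mathsf H_i(u_i')=0$, and
\[
\mathsf Y_i(u_i)-\mathsf Y_i(u_i')=\cos\beta_i-\cos(\beta_i+\tau_i)=\tau_i\int_0^1\sin(\beta_i+s\tau_i)\,ds,
\]
with $\beta_i$ evaluated on the graph of $u_i'$. We integrate the linearizations of $-\mathsf H_i$ and $\mathsf Y_i/\sin\theta$ along the segment from $u_i'$ to $u_i$. This gives linear operators $\cL_i,\cB_i$ and functions $f_i$ such that
\[
\cL_iv_i=0,\qquad\cB_iv_i=|\tau_i|f_i .
\]
By \eqref{eqn:lin-angle}, $(\cL_i,\cB_i,f_i)\to(\cL,\cB,1)$ smoothly on compact sets.

\emph{Step 2: Comparison with the median.} Choose a compact $K\subset\reg M\cap B_1$ with $\cH^n(K)>\frac34\cH^n(M\cap B_1)$. Let $\Lambda,\Lambda_1$ be the constants of Lemmas \ref{lem:harnack} and \ref{lem:jacobi} for $K$. Fix $L\geq\max\{2,2\Lambda\}$ with $L^\gamma\geq8\Lambda_1$.

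By (P1), for large $i$ the graphs of $u_i$ over $K$ and over $LK$ make up more than half of $M_i\cap B_1$ and $M_i\cap B_L$, respectively. On these graphs, the distance to $M_i'$ lies between $v_i/2$ and $2v_i$, because $Y\cdot\nu=1$. Therefore
\begin{equation}\label{eqn:median}
d_i(1)\geq\tfrac12\inf_Kv_i,\qquad d_i(L)\leq2\sup_{LK}v_i .
\end{equation}
Lemma \ref{lem:harnack} now gives $|\tau_i|\leq\Lambda\inf_Kv_i\leq L\,d_i(1)$.

\emph{Step 3: Decay.} If $\inf_Kv_i=0$ for infinitely many $i$, then Lemma \ref{lem:harnack} applied to $K\cup LK$ gives $d_i(L)=0$ for all large such $i$, and we are done. Otherwise, by Lemma \ref{lem:harnack} and Schauder estimates, a subsequence of $v_i/\inf_Kv_i$ converges smoothly on compact sets to some $\omega\geq0$. The limit satisfies $\inf_K\omega=1$, $\cL\omega=0$, and $\cB\omega=a$ for a constant $a\geq0$. By Lemma \ref{lem:jacobi} and \eqref{eqn:median}, for large $i$,
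\[
d_i(L)\leq4\Lambda_1L^{-2\gamma}\inf_Kv_i\leq8\Lambda_1L^{-2\gamma}d_i(1)\leq L^{-\gamma}d_i(1).\qedhere
\]
\end{proof}

\section{Maximum principle for cones}\label{sec:max}

Our goal in this section is the following statement, in which the cones may be singular away from the origin.

\begin{theorem}[Nested cones coincide]\label{thm:max}
If $C\subset C'$ are minimizing cones in $\R^{n+1}_+$ with the same angle $\theta$, then $C=C'$.
\end{theorem}

We first dispose of contact at points other than singular points of the boundary.

\begin{lemma}\label{lem:touch}
Let $E\subset E'$ be entire minimizers of $\cA_\theta$. Suppose that $M\cap M'$ contains either a point of $\R^{n+1}_+$, or a point of $\R^n$ which is regular for both. Then $E=E'$.
\end{lemma}

\begin{proof}
In the second case $M$ and $M'$ are locally ordered graphs, whose difference satisfies a homogeneous linear equation with a homogeneous oblique boundary condition. By the Hopf lemma they agree near the point. In the first case, Simon's strict maximum principle \cite{Sim87} applies in the open half-space: two area-minimizing boundaries with disjoint regular sets have disjoint supports. So in both cases $\reg M\cap\reg M'\cap\R^{n+1}_+\neq\emptyset$.

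By (P5), $\reg M\cap\R^{n+1}_+$ is connected, and its intersection with $M'$ is non-empty and relatively closed. At a point of this intersection, the tangent cones of $M'$ lie in a half-space and so are planes. Thus $M'$ is regular there, and agrees with $M$ nearby by the classical maximum principle. It follows that $M\subset M'$, and symmetrically $M'\subset M$. Hence $E'$ is either $E$ or its complement, and $E\subset E'$ gives $E=E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
We use induction on $n$. For $n\leq4$ both cones are flat by (P4), and the claim is clear. Let $n\geq5$, and suppose $C\neq C'$. By Lemma \ref{lem:touch}, $M\cap M'\subset\R^n$, and in particular $\cH^n(M\cap M')=0$.

\emph{Step 1: $M\cap M'=\{0\}$.} Suppose $z\in M\cap M'\setminus\{0\}$. Along a subsequence of any sequence of scales tending to zero, the blow-ups of $C$ and $C'$ at $z$ converge to nested minimizing cones which are invariant in the direction $z$. These coincide, by the inductive hypothesis for their cross-sections. They are not flat, by (P3) and Lemma \ref{lem:touch}.

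Let $d$ be the median gap of $M,M'$ with center $z$. We claim that there are $\rho_0>0$ and $L_0$ such that for each $\rho\leq\rho_0$,
\begin{equation}\label{eqn:step}
d(L\rho)\leq d(\rho)\quad\text{for some }L\in[2,L_0].
\end{equation}
Otherwise there are $\rho_i\to0$ for which the inequality fails for all $L\in[2,i]$. This contradicts Theorem \ref{thm:decay}, applied with $\tau_i=0$ to the blow-ups at the scales $\rho_i$.

Since $z\in M'$, we have $d(\rho)\leq\rho$. Iterating \eqref{eqn:step} from an arbitrary $\rho\le\rho_0$, we find $R\in(\rho_0,L_0\rho_0]$ with $d(R)\leq\rho$. So for every $a>0$,
\[
\cH^n\big(\{y\in M\cap B_{L_0\rho_0}(z):\dist(y,M')\leq a\}\big)\geq\tfrac12\cH^n(M\cap B_{\rho_0}(z)).
\]
Letting $a\to0$ gives $\cH^n(M\cap M')>0$, a contradiction.

\emph{Step 2: Translation.} Since $C\subset C'$, a point in the closures of both $C$ and $\R^{n+1}_+\setminus C'$ lies in $M\cap M'$. By Step 1, these two closed cones meet only at the origin. Hence for any $e\in\R^n$, the set $(C+e)\setminus C'$ is bounded.

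The sets $(C+e)\cap C'$ and $(C+e)\cup C'$ are therefore competitors for $C+e$ and $C'$, respectively. By \eqref{eqn:submod} in large balls, $(C+e)\cap C'$ is an entire minimizer. It is contained in $C+e$ and agrees with it outside a ball, so it equals $C+e$ by Lemma \ref{lem:touch}. Thus $C+e\subset C'$ for every $e\in\R^n$. As $C$ contains a ball, $C'$ contains a slab $\{a<x_1<b\}$. By dilation $C'=\R^{n+1}_+$, contradicting $M'\ne\emptyset$.
\end{proof}

\begin{cor}\label{cor:spine}
Let $C,C'\in\cC_\theta$ and $z\in\R^n$. If one of $C$ and $C'+z$ contains the other, then $C=C'$ and $z\in\spine C$.
\end{cor}

\begin{proof}
By dilation the same inclusion holds with $\lambda z$ in place of $z$, for every $\lambda>0$. Letting $\lambda\to0$ and using Theorem \ref{thm:max}, we get $C=C'$. Since $C$ and $C+\lambda z$ are ordered, $z\cdot\nu$ does not change sign on $\reg M$. So $\omega=|z\cdot\nu|$ solves $\cL\omega=0$, $\cB\omega=0$. It is $0$-homogeneous, and therefore vanishes by Lemma \ref{lem:jacobi}. This means that $C$ is invariant in the direction $z$.
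\end{proof}

\section{Ordered families}\label{sec:families}

Let $I,J,k$ be as in Theorem \ref{thm:dim}, and $\gamma$ as in Theorem \ref{thm:decay}. Throughout this section $(E_t)_{t\in I}$ is a family of subsets of $X$ such that
\begin{enumerate}
\item[(a)] for a fixed $r_0>0$, each $E_t$ minimizes $\cA_{\beta+t,h}$ in every ball $B_r(x)\subset U$ with $r\leq r_0$;
\item[(b)] $E_t\subset E_s$ whenever $s\leq t$.
\end{enumerate}

\begin{theorem}\label{thm:family}
The conclusions of Theorem \ref{thm:dim} hold for the sets $\sing M_t\cap\partial X\cap U$.
\end{theorem}

If $n<k$ these sets are empty by (P3), so we assume $\ell:=n-k\geq0$. It suffices to work in a fixed compact set $\Gamma\subset\partial X\cap U$. Fix a rotation-invariant metric for $L^1_{loc}$ convergence of subsets of $\R^{n+1}_+$. We call $(t,x)$ \emph{$\delta$-conical at scale $\rho$} if $x\in M_t\cap\Gamma$ and $(E_t)_{x,\rho}$ is within distance $\delta$ of $\cC_{\beta(x)+t}$. Set
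\[
Z(\delta,\rho_0)=\{(t,x):(t,x)\text{ is $\delta$-conical at every scale }\rho\leq\rho_0\}.
\]
By (P1) and (P3), for every $\delta>0$,
\begin{equation}\label{eqn:decomp}
\{(t,x):x\in\sing M_t\cap\Gamma\}\subset\bigcup_{j\geq1/\delta}Z(\delta,1/j).
\end{equation}

Both estimates below rest on the following observation.

\begin{lemma}\label{lem:limit}
Let $\delta_i\to0$, $\rho_i\to0$ and $t_i-t_i'\to0$. Suppose that $(t_i,x_i)$ and $(t_i',x_i')$ are $\delta_i$-conical at scale $\rho_i$, and that $\dist(x_i,x_i')\leq\rho_i$. Then, along a subsequence, $(E_{t_i})_{x_i,\rho_i}$ and $(E_{t_i'})_{x_i,\rho_i}$ converge to the same cone $C\in\cC_\theta$, for some $\theta\in J$. The rescaled coordinates of $x_i'$ converge to a point of $\spine C$.
\end{lemma}

\begin{proof}
Along a subsequence, $\beta(x_i)+t_i$ and $\beta(x_i')+t_i'$ converge to the same $\theta\in J$, and the rescaled coordinates of $x_i'$ converge to some $z\in\R^n$. The transition maps from the rescaled chart at $x_i'$ to that at $x_i$ converge to an isometry of $\R^{n+1}_+$ taking $0$ to $z$. By compactness of the non-flat cones, the two sets converge to $C$ and $C'+z$, with $C,C'\in\cC_\theta$. The limits are nested by (b), so Corollary \ref{cor:spine} applies.
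\end{proof}

\begin{lemma}[Separation of singular points]\label{lem:holder}
There is $\delta_0>0$ with the following property. For each $\rho_0\leq\delta_0$ there is a constant $\Lambda_2$ such that
\[
|t-t'|\leq\Lambda_2\dist(x,x')^{1+\gamma}
\]
for all $(t,x),(t',x')\in Z(\delta_0,\rho_0)$ with $|t-t'|\leq\delta_0$.
\end{lemma}

\begin{proof}
Let $d$ be the median gap of $M_t,M_{t'}$ with center $x$. We claim that for small $\delta_0$ the following holds. Suppose $(t,x)$ and $(t',x')$ are $\delta_0$-conical at a scale $\rho\leq\delta_0$, with $|t-t'|\leq\delta_0$ and $\dist(x,x')\leq\delta_0\rho$. Then there is $L\in[2,1/\delta_0]$ such that
\begin{equation}\label{eqn:onestep}
d(L\rho)\leq L^{-\gamma}d(\rho),\qquad|t-t'|\leq L\,d(\rho)/\rho .
\end{equation}
Indeed, take counterexamples with $\delta_0=1/i$ and rescale them to unit scale. By Lemma \ref{lem:limit} and (b), a subsequence satisfies the hypotheses of Theorem \ref{thm:decay} with $\tau_i=t_i'-t_i$. Then \eqref{eqn:decay} gives \eqref{eqn:onestep} for some large $i$, a contradiction.

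Now take $(t,x),(t',x')$ as in the statement. We may assume $\dist(x,x')<\delta_0^2\rho_0$. Choose any $r$ with $\dist(x,x')<r<\delta_0^2\rho_0$, and put $s_0=r/\delta_0$. Since $x'\in M_{t'}$, we have $d(s_0)\leq2s_0$.

As long as $s_j<\delta_0\rho_0$, apply \eqref{eqn:onestep} at the scale $s_j$ and set $s_{j+1}=Ls_j$. This stops at a scale $s\in[\delta_0\rho_0,\rho_0]$, where $d(s)\leq2s_0(s_0/s)^\gamma$. The second inequality of \eqref{eqn:onestep} at the scale $s$ gives
\[
|t-t'|\leq\frac2{\delta_0}\Big(\frac{s_0}s\Big)^{1+\gamma}\leq\frac2{\delta_0}\Big(\frac r{\delta_0^2\rho_0}\Big)^{1+\gamma}.
\]
Let $r$ decrease to $\dist(x,x')$.
\end{proof}

\begin{lemma}[Covering the singular points]\label{lem:cover}
For every $s>\ell$ there is $\delta\in(0,\delta_0]$ with the following property. Let $\rho_0\leq\delta$, let $I'\subset I$ be an interval of length at most $\delta$, and set
\[
S=\{x:(t,x)\in Z(\delta,\rho_0)\text{ for some }t\in I'\}.
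\]
Then $S$ can be covered by $O(r^{-s})$ balls of radius $r$, as $r\to0$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1/20)$. We claim that, if $\delta$ is small, then for each $x\in S$ and $\rho\leq\rho_0$ the set $S\cap B_\rho(x)$ lies, in Fermi coordinates at $x$, within $\eps\rho$ of a subspace of dimension at most $\ell$.

Otherwise we find counterexamples $(t_i,x_i,\rho_i)$ with $\delta_i\to0$. Along a subsequence, $(E_{t_i})_{x_i,\rho_i}$ converges to a cone $C\in\cC_\theta$ with $\theta\in J$, and $\dim\spine C\leq\ell$ by \eqref{eqn:spine}. Since the claim fails for the subspace $\spine C$, there are pairs $(t_i',x_i')$ as in Lemma \ref{lem:limit} whose rescaled points stay at distance at least $\eps$ from it. This contradicts Lemma \ref{lem:limit}.

By the claim, a maximal $10\eps\rho$-separated subset of $S\cap B_\rho(x)$ has at most $c(n)\eps^{-\ell}$ points. Choose $\eps$ with $c(n)\eps^{-\ell}\leq(10\eps)^{-s}$. Then $S\cap B_\rho(x)$ is covered by at most $(10\eps)^{-s}$ balls of radius $10\eps\rho$ centered in $S$. Cover $S$ by finitely many balls of radius $\rho_0$ centered in $S$, and iterate.
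\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Fix $s>\ell$, and take $\delta$ from Lemma \ref{lem:cover}. By \eqref{eqn:decomp}, the singular pairs $(t,x)$ are covered by countably many sets $Z'=Z(\delta,\rho_0)\cap(I'\times\Gamma)$, with $\rho_0\leq\delta$ and $I'$ of length at most $\delta$. Fix one of them.

By Lemmas \ref{lem:holder} and \ref{lem:cover}, for each $j$ we can cover $Z'$ by $O(2^{js})$ products of an interval of length $O(2^{-j(1+\gamma)})$ and a ball of radius $2^{-j}$. In particular, the projection of $Z'$ to $I$ has dimension at most $s/(1+\gamma)$. Taking the countable union and letting $s\downarrow\ell$ proves conclusion (1).

Now let $\ell\geq2$, and let $N_j(t)$ be the number of these products whose interval contains $t$. Then $\int_IN_j\,dt=O(2^{j(s-1-\gamma)})$. For $b>s-1-\gamma$ it follows that
\[
\sum_j2^{-jb}N_j(t)<\infty\qquad\text{for almost every }t.
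\]
The slice $\{x:(t,x)\in Z'\}$ is covered by $N_j(t)$ balls of radius $2^{-j}$, so it is $\cH^b$-null for such $t$. Taking the countable union, and then sequences $s\downarrow\ell$ and $b\downarrow\ell-1-\gamma$, proves conclusion (2).
\end{proof}

\section{Regularity and main theorems}\label{sec:proofs}

It remains to pass from one ordered family to all minimizers. We do this in a form which also covers the proof of Theorem \ref{thm:drop}.

\begin{theorem}\label{thm:class}
Let $\cK$ be a non-empty class of sets of finite perimeter in $X$, closed under $L^1$ limits of sequences with bounded perimeter. For $t\in I$ let $\cM_t$ be the set of minimizers of $\cA_{\beta+t,h}$ in $\cK$. Assume that
\begin{enumerate}
\item[(i)] the union and the intersection of any two elements of $\bigcup_{t}\cM_t$ belong to $\cK$;
\item[(ii)] for a fixed $r_0>0$, every $E\in\cM_t$ minimizes $\cA_{\beta+t,h}$ in all balls $B_r(x)\subset U$ with $r\leq r_0$.
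\end{enumerate}
Then the conclusions of Theorem \ref{thm:dim} hold.
\end{theorem}

\begin{proof}
By compactness and lower semicontinuity, $\cM_t$ is non-empty and has an element $E_t$ of least volume. Let $s\leq t$, and let $E\in\cM_s$ and $E'\in\cM_t$ have wetted regions $W$ and $W'$. From \eqref{eqn:submod},
\begin{align*}
&\cA_{\beta+s,h}(E\cup E')+\cA_{\beta+t,h}(E\cap E')\\
&\qquad\leq\cA_{\beta+s,h}(E)+\cA_{\beta+t,h}(E')-\int_{W'\setminus W}\big(\cos(\beta+s)-\cos(\beta+t)\big)\,d\cH^n .
\end{align*}
The integrand is non-negative, and positive if $s<t$. By (i) and minimality, $E\cap E'\in\cM_t$, and $W'\subset W$ if $s<t$. Taking $E'=E_t$, we see that $E_t\subset E$ for all $E\in\cM_s$ with $s\leq t$. So Theorem \ref{thm:family} applies to $(E_t)_{t\in I}$.

For each $t$, consider the smallest interval containing the wetted areas $\cH^n(W)$ of all $E\in\cM_t$. By the above, these intervals have disjoint interiors. Hence for all but countably many $t$, every $E\in\cM_t$ has the same wetted area as $E_t$, and therefore the same wetted region.

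Fix such $t$ and $E$, and let $x\in\sing M\cap\partial X\cap U$. We show that $x\in\sing M_t$, which finishes the proof. Blow up $E_t$ and $E$ at $x$ along a common sequence of scales. The limits $C'\subset C$ have the same wetted region by (P1), and $C$ is a non-flat cone. By (P5) this wetted region is neither empty nor all of $\R^n$, so $C'$ has non-empty interface. Thus $x\in M_t$, and $C'$ is a minimizing cone by (P3). Theorem \ref{thm:max} gives $C'=C$, so $x\in\sing M_t$.
\end{proof}

We now prove the theorems stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Apply Theorem \ref{thm:class} to $\cK=\{E:E\setminus U=E_*\setminus U\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n\leq6$ there are no interior singularities, by (P2). By (P4) we may apply Theorem \ref{thm:dim}(1) with $k=5$. The exceptional set then has dimension at most $1/(1+\gamma)<1$.

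Suppose $U=X$, and let $t_i\to t$ be exceptional values with singular minimizers $E_i\in\cM_{t_i}$. A subsequence converges to an element of $\cM_t$, which is singular by (P1) and (P2). So the exceptional set is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
We call a minimizer of $\cA_{\beta,h}$ among sets of volume $m$ a \emph{droplet} for $(\beta,h,m)$.

\emph{Step 1: Volume-fixing variations.} The sets with a given perimeter bound and with volume in a compact subinterval of $(0,|X|)$ form an $L^1$-compact family. Since $X$ is connected, there are finitely many smooth vector fields $Y$,, compactly supported in $\mathring X$, such that each set $G$ in the family has $\int_G\operatorname{div}Y\geq1$ for one of them. Flowing by this field attains every volume in a uniform neighborhood of $|G|$. Along the flow, the energy is a function of the volume with uniformly bounded $C^2$ norm.

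This has two consequences. First, droplets are almost-minimizers in the sense of \cite{DPM}, with constants locally uniform in $(\beta,h,m)$. Second, the profile
\[
P(m)=\min\{\cA_{\beta,h}(G):|G|=m\}
\]
is locally Lipschitz and locally semiconcave, hence twice differentiable at almost every $m$.

\emph{Step 2: Openness.} Suppose that all droplets for $(\beta,h,m)$ are smooth, and let $E_i$ be droplets for triples converging to $(\beta,h,m)$. By Step 1, a subsequence converges to a droplet for $(\beta,h,m)$. The compactness and $\eps$-regularity theorems of \cite{DPM} hold for almost-minimizers. They show that for large $i$ the interface $M_i$ is a $C^1$ hypersurface with boundary, with H\"older continuous normal. It is then smooth by Schauder theory.

\emph{Step 3: Removing the constraint.} To prove density, we may start from a triple $(\beta,h,m)$ such that $P$ is twice differentiable at $m$. Let $E$ be a droplet and put $\lambda=P'(m)$. There is a constant $c_1$ such that, for every $G$ with $|G\Delta E|$ small,
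\begin{equation}\label{eqn:profile}
\cA_{\beta,h-\lambda}(G)-\cA_{\beta,h-\lambda}(E)\geq P(|G|)-P(m)-\lambda(|G|-m)\geq-c_1|G\Delta E|^2 .
\end{equation}

Fix $\alpha<\alpha'<1$. Define $\psi\in C^{0,\alpha'}(X)$ to be $-\dist(\cdot,M)^{\alpha'}$ in $E$ and $\dist(\cdot,M)^{\alpha'}$ outside $E$. The lower density bound for $M$ gives $|\{\dist(\cdot,M)<r\}|\leq c_2r$ for all $r>0$. Thus at least half of $G\Delta E$ lies at distance at least $|G\Delta E|/(2c_2)$ from $M$, and for some $c_3>0$,
\begin{equation}\label{eqn:psi}
\int_G\psi-\int_E\psi=\int_{G\Delta E}|\psi|\geq c_3|G\Delta E|^{1+\alpha'}\qquad\text{for all }G.
\end{equation}

Fix $\eps>0$. Since $1+\alpha'<2$, by \eqref{eqn:profile} and \eqref{eqn:psi} there is $v_0>0$ such that on the class $\cK=\{G:|G\Delta E|\leq v_0\}$ we have
\begin{equation}\label{eqn:strict}
\cA_{\beta,h-\lambda+\eps\psi}(G)-\cA_{\beta,h-\lambda+\eps\psi}(E)\geq\tfrac12\eps c_3|G\Delta E|^{1+\alpha'} .
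\end{equation}

\emph{Step 4: Density.} Choose smooth functions $\psi_j\to\psi$ in $C^{0,\alpha}$. As $j\to\infty$, the functionals
\[
\mathcal F_{j,t}=\cA_{\beta+t,\,h-\lambda+\eps\psi_j},\qquad0\leq t\leq1/j,
\]
converge to $\cA_{\beta,h-\lambda+\eps\psi}$, uniformly in $t$ and over all sets. By \eqref{eqn:strict}, their minimizers in $\cK$ converge uniformly to $E$ in $L^1$. For large $j$ they all satisfy $|G\Delta E|\leq v_0/3$, so hypotheses (i) and (ii) of Theorem \ref{thm:class} hold with $U=X$. Hence there is $t_j\in[0,1/j]$ such that all minimizers of $\mathcal F_j:=\mathcal F_{j,t_j}$ in $\cK$ are smooth. Let $E_j$ be one of them, and put $m_j=|E_j|$, so that $m_j\to m$.

Let $G_j$ be any droplet for $(\beta+t_j,h+\eps\psi_j,m_j)$. Since $|G_j|=|E_j|$,
\begin{equation}\label{eqn:chain}
\mathcal F_j(G_j)\leq\mathcal F_j(E_j)\leq\mathcal F_j(E).
\end{equation}
Every subsequential limit $G$ of the $G_j$ has volume $m$. By \eqref{eqn:chain} and lower semicontinuity it satisfies
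\[
\cA_{\beta,h}(G)+\eps\int_{G\Delta E}|\psi|\leq\cA_{\beta,h}(E).
\]
As $E$ is a droplet, this forces $G=E$. So for large $j$, every such $G_j$ lies in $\cK$. By \eqref{eqn:chain} it minimizes $\mathcal F_j$ in $\cK$, and is therefore smooth.

Thus for large $j$ all droplets for $(\beta+t_j,h+\eps\psi_j,m_j)$ are smooth. Taking $\eps$ small and then $j$ large makes this triple as close as we like to $(\beta,h,m)$.
\end{proof}

\end{document}
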